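\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{Assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Diagonal cycles and arithmetic theta lifts]
{On a Gross--Kohnen--Zagier theorem and the arithmetic
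Gan--Gross--Prasad conjecture for $(\rU(n+1),\rU(n))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$, we determine in the Chow group the components of the
arithmetic diagonal cycle for $(\rU(n+1),\rU(n))$ attached to a pair of
tempered theta lifts from quasi-split unitary groups. Each is a
Fourier--Jacobi period times an arithmetic theta lift, with no condition on
the ramification. We deduce the height formula of the arithmetic
Gan--Gross--Prasad conjecture for these endoscopic components whenever the
arithmetic inner product formula of Li and Liu applies. Conversely, we show
that the former formula implies the latter.
\end{abstract}

\maketitle

\section{Introduction}
The Gross--Zagier formula \cite{GZ} has two conjectural generalizations to
unitary Shimura varieties. The first is the arithmetic Gan--Gross--Prasad
conjecture \cite[\S27]{GGP}, \cite{RSZ}. It concerns the diagonal cycle in a
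product of two Shimura varieties, and its refinement \cite{Xue1} expresses the
height of this cycle by the central derivative of a Rankin--Selberg
$L$-function. The second is the arithmetic inner product formula, proposed by
Kudla and made precise by Liu \cite{Liu1}. It concerns arithmetic theta lifts,
and Li and Liu \cite{LL1,LL2} proved it under local conditions. For
$(\rU(3),\rU(2))$, Xue \cite{Xue1} deduced endoscopic cases of the first from
the second. Here we find the relation between the two kinds of cycles in every
dimension. As in the theorem of Gross, Kohnen and Zagier \cite{GKZ}, infinitely
many cycles turn out to lie on one line, and their positions are square roots
of central $L$-values.

We need some preparation before stating the results.

\subsection*{Notation}
Let $F\ne\Q$ be a totally real field with adele ring $\A$, and $E/F$ a CM
extension with quadratic character $\eta$. Let $\psi$ be the standard
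character of $\A/F$. We fix a unitary character $\chi$ of
$\A_E^\times/E^\times$ with $\chi|_{\A^\times}=\eta$. We write $G_k$ for the
quasi-split group $\rU(k,k)$, and $[G]=G(F)\backslash G(\A)$. All
$L$-functions are complete, and $\Delta_m=\prod_{i=1}^mL(i,\eta^i)$.

The letter $S$ denotes a sufficiently large finite set of places. It contains
the real places, and all data under discussion, including vectors, are
unramified outside it. A subscript (resp.\ superscript) $S$ indicates the
product over the places in (resp.\ outside) $S$. Adelic groups carry Tamagawa
measures (Section~\ref{ss:measures}), decomposed so that the standard maximal
compact subgroup outside $S$ has volume one.

\subsection{Arithmetic diagonal cycle}
A totally positive definite incoherent Hermitian space $U$ of rank $m$ over
$\A_E$ gives a tower of smooth projective Shimura varieties $X(U)_K$ of
dimension $m-1$ over $E$, indexed by neat open compact subgroups
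$K\subset\rU(U)(\A_f)$. We put $\CH^k(X(U))=\varinjlim_K\CH^k(X(U)_K)_\C$, and
denote by $\vol(K)$ the volume of $\rU(U)(F_\infty)K$.

Fix $n\ge2$ and such a space $V_n$ of rank $n$. Let $\mathsf L=Ee$ be a
Hermitian line with $\lambda=(e,e)$ totally positive. Put
$V_{n+1}=V_n\oplus\mathsf L_\A$ and $H_n=\rU(V_n)$. Of the two spaces $V_n$ and
$V_{n+1}$, we call the one of even rank $V$ and the one of odd rank $V'$. Their
ranks are $2r$ and $2r'+1$, where $r'=r$ for even $n$ and $r'=r-1$ for odd $n$.
We set
\[
H=\rU(V),\quad H'=\rU(V'),\quad X=X(V),\quad X'=X(V'),\quad G=G_r,\quad G'=G_{r'}.
\]

The diagonal cycle is the image of $X(V_n)$ in $X\times X'$. We view it as a
correspondence. For $z\in\CH^{r'}(X'_{K_1})_\C$ and $K\subset H(\A_f)$, take an
open compact subgroup $K_0$ of $H_n(\A_f)$ contained in $K$ and $K_1$. Let $q$
and $q'$ be the maps from $X(V_n)_{K_0}$ to $X_K$ and $X'_{K_1}$. Then
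\[
D_K(z)\coloneqq\frac{\vol(K_0)}{\vol(K)}\,q_*q'^*z\in\CH^r(X_K)_\C
\]
does not depend on $K_0$ or $K_1$.

\subsection{Arithmetic theta lifts}
Let $\omega=\omega_U$ be the Weil representation of $G_k(\A)\times\rU(U)(\A)$
on Schwartz functions on $U^k$, with splitting character $1$ for $U=V$ and
$\chi$ for $U=V'$. Let $\cS(U^k)$ be the subspace of functions whose
archimedean component is the Gaussian $\phi^0$. Let $\cA(U,k)$ be the space of
holomorphic automorphic forms on $G_k(\A)$ of the same weight as $\phi^0$. For
$\phi\in\cS(U^k)$, Kudla's generating series of special cycles is an element
$Z_\phi\in\cA(U,k)\otimes\CH^k(X(U))$, by a theorem of Raum \cite{Ra}.

Let $\sigma$ and $\sigma'$ be irreducible tempered cuspidal automorphic
representations of $G(\A)$ and $G'(\A)$. Put $\sigma^\circ=\sigma\cap\cA(V,r)$,
$\sigma'^\circ=\sigma'\cap\cA(V',r')$ and
\[
\pi=\bigl(\cS(V^r)\otimes\overline{\sigma^\circ}\bigr)_{G(\A_f)},\qquad
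\pi'=\bigl(\cS(V'^{\,r'})\otimes\overline{\sigma'^\circ}\bigr)_{G'(\A_f)}.
\]
\emph{We always assume that $\pi$ and $\pi'$ are non-zero.} They are
irreducible tempered representations of $H(\A_f)$ and $H'(\A_f)$ by
Lemma~\ref{l:theta}. We let the compact groups $H(F_\infty)$ and
$H'(F_\infty)$ act trivially. Write $\theta(\phi,f)$ for the class of
$\phi\otimes\bar f$. The arithmetic theta lift is the equivariant map
\[
\Theta\colon\pi\to\CH^r(X),\qquad
\Theta(\theta(\phi,f))=\int_{[G]}Z_\phi(g)\overline{f(g)}\,dg .
\]
The map $\pi'\to\CH^{r'}(X')$ defined in the same way is injective by
Proposition~\ref{p:geometric}, and we identify $\pi'$ with its image. Thus
$\pi'$ is a space of cycles of middle dimension on $X'$.

We equip $\pi$ and $\pi'$ with the inner products
\begin{align}
\label{e:ip}
\ip{\theta(\phi_1,f_1),\theta(\phi_2,f_2)}
&=\frac1c\int_{G_S}\ip{\omega(g)\phi_1,\phi_2}\,
\overline{\ip{\sigma(g)f_1,f_2}}\,dg,\\
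\label{e:ip'}
\ip{z_1,z_2}&=(-1)^{r'}\vol(K_1)\deg_{X'_{K_1}}(z_1\cdot\bar z_2).
\end{align}
Here $c=\Delta_{2r}^S\,L_S(\frac12,\Sigma)$, and $\Sigma$, $\Sigma'$ denote the
base change lifts of $\sigma$, $\sigma'$ \cite{Mok}.

Put $\Pi'=\Sigma'^\vee\otimes\chi$. The parameters of $\bar\pi$ and $\pi'$ are
$\Sigma$ and $\Pi'\boxplus1$, so $\pi'$ is endoscopic. Accordingly we put
\begin{gather*}
L(s,\bar\pi\times\pi')=L(s,\Sigma)\,L(s,\Sigma\times\Pi'),\qquad
L(s,\pi,\Ad)=L(s,\Sigma,\As^+),\\
L(s,\pi',\Ad)=L(s,\Sigma',\As^+)\,L(s,\Pi')\,L(s,\eta).
\end{gather*}
Let $\beta$ be the total number of cuspidal summands of $\Sigma$ and
$\Pi'\boxplus1$. For $z\in\pi'$ and $a\in\pi$, the local period and its
normalization are
\begin{gather*}
\alpha_S(z,a)=\int_{H_{n,S}}\ip{\pi'(h)z,z}\,\overline{\ip{\pi(h)a,a}}\,dh,\\
\alpha^\natural(z,a)=\frac{L_S(1,\pi,\Ad)L_S(1,\pi',\Ad)}
{\Delta_{n+1,S}\,L_S(\frac12,\bar\pi\times\pi')}\,\alpha_S(z,a).
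\end{gather*}
By \cite{Ha}, the integral converges and $\alpha^\natural$ is independent of $S$.

\subsection{A Gross--Kohnen--Zagier theorem}
We shall see that $D_K(z)$, for $z\in\pi'$, lies in a Hecke module which is the
direct sum of a $\pi$-isotypic submodule and a submodule without subquotient
$\pi$. We denote its component in the first summand by $D_K(z)_\pi$. It is the
image of $D_K(z)$ under a Hecke operator which is the identity on $\pi^K$.

\begin{theorem}\label{t:cycle}
Let $z\in\pi'$. Then
\begin{equation}\label{e:cycle}
D_K(z)_\pi=\Theta(p)\quad\text{in }\CH^r(X_K)_\C,
\end{equation}
where $p\in\pi^K$ is the vector given by Fourier--Jacobi periods in
Proposition~\ref{p:seesaw}. For every $a\in\pi^K$ it satisfies
\begin{equation}\label{e:position}
|\ip{p,a}|^2=\frac{\Delta_{n+1}}{2^\beta}\,
\frac{L(\frac12,\Sigma\times\Pi')}{L(1,\pi,\Ad)L(1,\pi',\Ad)}\,
\alpha^\natural(z,a).
\end{equation}
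\end{theorem}

For a unit vector $a\in\pi^K$, let $D(z,a)$ be the image of $D_K(z)_\pi$ under
a Hecke operator which acts on $\pi^K$ as the orthogonal projection to $\C a$.
Then $D(z,a)=\ip{p,a}\Theta(a)$. So when $\mathsf L$, $\chi$, $\sigma'$, $z$ and
$n\in\{2r-1,2r\}$ vary, all these cycles lie on the line $\C\,\Theta(a)$.

\begin{corollary}\label{c:criterion}
We have $D_K(z)_\pi\ne0$ for some $K$ and $z\in\pi'$ if and only if the
following three conditions hold:
\begin{enumerate}
\item $\Theta\ne0$;
\item $\operatorname{Hom}_{H_n(\A_f)}(\pi'\otimes\bar\pi,\C)\ne0$;
\item $L(\frac12,\Sigma\times\Pi')\ne0$.
\end{enumerate}
\end{corollary}

\begin{Remark}
In particular, the vanishing of $L(\frac12,\Sigma\times\Pi')$ makes the cycle
zero modulo rational equivalence. This would not follow from a height formula,
as the height pairing is not known to be non-degenerate. The identity
\eqref{e:cycle} also passes to $p$-adic Abel--Jacobi classes and to $p$-adic
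heights. For $\Theta$, these were studied by Disegni and Liu \cite{DL}.
\end{Remark}

\subsection{The arithmetic Gan--Gross--Prasad conjecture}
The following are the conditions of \cite[Theorem~1.5]{LL2}.

\begin{Assumption}\label{a:LL}
\leavevmode
\begin{enumerate}
\item All places of $F$ above $2$ split in $E$.
\item If $v$ ramifies in $E$, then $v$ is unramified over $\Q$ and $\sigma_v$
is spherical for the stabilizer of $\mathcal O_{E_v}^{2r}$.
\item If $v$ is inert in $E$, then either $\sigma_v$ is unramified for this
stabilizer, or $\sigma_v$ is almost unramified and $v$ is unramified over $\Q$.
\item The split or inert places where $\sigma_v$ is not unramified lie in the
set $\mathtt V_F^\heartsuit$ of \cite[Definition~1.1]{LL2}. This is automatic
if $E$ is Galois over $\Q$ or contains an imaginary quadratic field.
\item If some $\sigma_v$ is almost unramified, then
\cite[Hypothesis~6.6]{LL1}, which describes the Galois action on the
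cohomology of $X$, holds.
\end{enumerate}
\end{Assumption}

We denote by $\ip{\ ,\ }_{\mathrm{BB}}$ the normalized Beilinson--Bloch height
pairing of \cite{LL1}, that is, $\vol(K)$ times Beilinson's pairing on $X_K$.

\begin{theorem}\label{t:height}
Suppose that $\sigma$ satisfies Assumption~\ref{a:LL}. Then for every
$\sigma'$, every $z\in\pi'$ and every unit vector $a\in\pi$,
\begin{equation}\label{e:height}
\ip{D(z,a),D(z,a)}_{\mathrm{BB}}=(-1)^r\,\frac{\Delta_{n+1}}{2^\beta}\,
\frac{L'(\frac12,\bar\pi\times\pi')}{L(1,\pi,\Ad)L(1,\pi',\Ad)}\,
\alpha^\natural(z,a).
\end{equation}
In particular, some $D(z,a)$ has non-zero height if and only if
$L'(\frac12,\bar\pi\times\pi')\ne0$ and
$\operatorname{Hom}_{H_n(\A_f)}(\pi'\otimes\bar\pi,\C)\ne0$.
\end{theorem}

The ramification of $\sigma'$, $\chi$ and $\lambda$ is arbitrary. The
incoherence of $V$ means that the number of almost unramified places is
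congruent to $r[F:\Q]+1$ modulo $2$. For $r[F:\Q]$ odd this number may be zero,
and then (5) is empty. So Theorem~\ref{t:height} has cases free of this
hypothesis for every $n\ge2$ with $n\equiv1,2\pmod 4$.

\begin{Remark}
For a unit vector $z$, the cycle $D(z,a)\times\bar z$ on $X\times X'$ is, up to
sign, the image of the normalized diagonal cycle under a Hecke operator on $X$
and the projector $(-1)^{r'}\vol(K_1)\,z\times\bar z$ on $X'$. By the
projection formula its height is $(-1)^{r'}$ times \eqref{e:height}, with the
total sign $(-1)^n$. This is the sense in which \eqref{e:height} is the refined
conjecture. The conjecture is usually stated with Hecke operators on both
factors. One expects that homologically equivalent projectors give the same
height, but we do not prove this. Nor do we treat the multiplicity of
$\pi\boxtimes\bar\pi'$ in the whole Chow group.
\end{Remark}

\begin{Remark}
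The case $n=1$ is the formula of \cite{GZ,YZZ2}, and Xue \cite{Xue1} proved
endoscopic cases for $n=2$. To our knowledge, no case with $n\ge3$ has appeared
for the Beilinson--Bloch height. Disegni and Zhang \cite{DZ} proved a $p$-adic
formula for stable representations by relative trace formulas.
\end{Remark}

Finally, the comparison can be reversed.

\begin{theorem}\label{t:converse}
Let $n$ be even, and fix $\sigma$, $\mathsf L$ and $\chi$, with arbitrary
ramification. There are infinitely many $\sigma'$ for which (2) and (3) of
Corollary~\ref{c:criterion} hold. For each of them, the cycles $D_K(z)_\pi$
span $\Theta(\pi)$. If the height pairing is defined on $\Theta(\pi)$ as an
invariant form, then \eqref{e:height} for any one of these $\sigma'$ is
equivalent to the arithmetic inner product formula \eqref{e:aipf} for $\sigma$.
\end{theorem}

\begin{Remark}
For even $n$ we follow the arithmetic seesaw of Xue \cite{Xue1}, who also
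introduced the use of a duality between doubling integrals. In \cite{Xue2} he
applied Fourier--Jacobi periods to the cohomology class of the diagonal cycle.
For odd $n$ we use instead the Fourier--Jacobi expansion of the generating
series, which goes back to W.~Zhang's thesis (see \cite{YZZ1}). Two of our
inputs, \cite{BLX} and \cite{Ra}, are recent preprints. We also use the
endoscopic classification \cite{Mok}.
\end{Remark}

\subsection{Organization of the paper}
Section~\ref{s:setup} collects the results we quote and defines the
$\pi$-component. In Section~\ref{s:seesaw} we prove \eqref{e:cycle}. In
Section~\ref{s:local} we reduce \eqref{e:position} to a local identity and then
prove that identity. The remaining statements are deduced in
Section~\ref{s:end}.

\section{Set up}\label{s:setup}
\subsection{Measures}\label{ss:measures}
Vector spaces carry the self-dual measures for $\psi$. Let $U$ have rank $m$,
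and write $T(x)$ for the Gram matrix of a tuple $x$ of vectors. There is a
unique Haar measure $d^0h$ on $\rU(U_v)$ such that
\begin{equation}\label{e:measure}
\int_{U_v^m}\Phi(x)\,dx=\int\!\!\int_{\rU(U_v)}\Phi(h^{-1}x_T)\,d^0h\,dT .
\end{equation}
Here $T$ runs over the non-degenerate Gram matrices, and $T(x_T)=T$. We give
$\rU(U)_S$ the measure $(\Delta_m^S)^{-1}\prod_{v\in S}d^0h_v$. For coherent $U$
this yields the Tamagawa measure. For incoherent $U$ it is the measure used in
\cite[\S3]{LL1}. Likewise the measure on $G_S$ is
$(\Delta^S_{2r})^{-1}\prod_{v\in S}d^0g_v$, where the $d^0g_v$ come from an
$F$-rational invariant form, up to constants with product one.

Let $\mathcal L$ be the tautological line bundle on $X(U)_K$. The Tamagawa
number of a unitary group is $2$, and the compact dual of the ball is
$\mathbb P^{m-1}$. So Hirzebruch proportionality gives
\begin{equation}\label{e:degree}
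\vol(K)\deg c_1(\mathcal L)^{m-1}=2 .
\end{equation}

\subsection{Weil representation and theta correspondence}
With splitting character $\chi_U$, the Siegel parabolic subgroup of $G_k$ and
the group $\rU(U)$ act by
\begin{gather*}
\omega(m(a))\phi(x)=\chi_U(\det a)|\det a|_E^{m/2}\phi(xa),\\
\omega(n(b))\phi(x)=\psi(\operatorname{tr}bT(x))\phi(x),\qquad
\omega(h)\phi(x)=\phi(h^{-1}x).
\end{gather*}
We take $\chi_{\mathsf L}=\chi$ for even $n$ and $\chi_{\mathsf L}=\chi^{-1}$ for
odd $n$. Then $\omega_{V_{n+1}}=\omega_{V_n}\otimes\omega_{\mathsf L}$.

At the real places, $\phi^0$ and the elements of $\sigma^\circ$ are lowest
weight vectors of the same weight in unitary representations. Hence
\begin{equation}\label{e:real}
\ip{\sigma(g)f_1,f_2}=\ip{f_1,f_2}\,
\frac{\ip{\omega(g)\phi^0,\phi^0}}{\|\phi^0\|^2}
\qquad(g\in G(F_\infty),\ f_i\in\sigma^\circ).
\end{equation}

\begin{lemma}\label{l:theta}
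At a finite place, consider a unitary dual pair of ranks $k$ and
$m\in\{k,k+1\}$. The full theta lift of an irreducible tempered representation
of the first group is zero, or irreducible and tempered. Non-isomorphic
representations do not have isomorphic non-zero lifts.
\end{lemma}

\begin{proof}
At non-split places this is \cite[Theorems~4.1 and~4.4]{GI2} together with
Howe duality \cite{GT}. At a split place, filter the Schwartz space of
$k\times m$ matrices by the rank $j$. For $j<k$, the graded piece is a
representation of $\GL_k$ obtained by normalized induction from
$\GL_j\times\GL_{k-j}$, where $\GL_{k-j}$ acts by a character of absolute value
$|\det|^{-(m-j)/2}$. By Casselman's criterion it has no tempered quotient. So
the full lift of a tempered $\tau$ is a quotient of the contribution of $j=k$.
Up to a unitary twist of $\tau$, this is the induced representation
$\tau^\vee\times1_{m-k}$, which is irreducible and tempered and determines
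$\tau$.
\end{proof}

We also recall the doubling construction. Let $P$ be the Siegel parabolic
subgroup of $G_{2k}$, and put $\mathcal F_\Phi(g)=\omega(g)\Phi(0)$ for a
Schwartz function $\Phi$ on $U_v^{2k}$. There are an embedding
$\iota\colon G_k\times G_k\to G_{2k}$ and an element $\gamma\in G_{2k}(F)$ such
that $g\mapsto P\gamma\,\iota(g,1)$ is an open embedding of $G_k$ into
$P\backslash G_{2k}$, and
\begin{equation}\label{e:doubling}
\mathcal F_{\phi_1\otimes\bar\phi_2}(\gamma\,\iota(g,1))
=\varepsilon_v\ip{\omega(g)\phi_1,\phi_2}.
\end{equation}
The constant $\varepsilon_v$ has absolute value one and comes from the $k$-th
power of the Weil index of $U_v$. For incoherent $U$ we have
$\prod_v\varepsilon_v=(-1)^k$.

In the situation of Lemma~\ref{l:theta}, the local integral occurring in
\eqref{e:ip} is a positive semi-definite form \cite[Appendix]{HLS}. It is
non-zero when the theta lift is non-zero \cite[\S8]{Ya}, \cite[\S11]{GQT}. For
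$(G,H)$ and normalized unramified data it equals
$L(\frac12,\Sigma_v)/\Delta_{2r,v}$. Hence \eqref{e:ip} is an inner product
which is independent of $S$.

\subsection{Generating series}
For $K$-invariant $\phi\in\cS(U^k)$, the generating series is
\begin{equation}\label{e:series}
Z_\phi(g)=\sum_{x}\omega(g)\phi(x)\,Z(x)_K .
\end{equation}
The sum is over the $K$-orbits of $x\in U_f^k$ whose components span a totally
positive definite Hermitian space over $E$, say of dimension $j$. The
archimedean component of $x$ is any tuple with the same Gram matrix. The cycle
$Z(x)_K$ is the push-forward of $c_1(\mathcal L^\vee)^{k-j}$ from the Shimura
variety of $x^\perp$ of level $K\cap\rU(x^\perp)$.

By \cite[Theorem~A and Corollary~B]{Ra}, \eqref{e:series} is the Fourier
expansion of an element of the algebraic tensor product
$\cA(U,k)\otimes\CH^k(X(U)_K)_\C$. The map $\phi\mapsto Z_\phi$ is equivariant
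for $G_k(\A_f)\times\rU(U)(\A_f)$. For $\xi\in\cS(\mathsf L_\A^k)$, put
$\vartheta_\xi(g)=\sum_{y\in\mathsf L^k}\omega(g)\xi(y)$. The pull-back formula
\cite[I, \S3]{Liu1} (cf.\ \cite[\S3]{YZZ1}, \cite[\S4.4]{Xue1}) states that
\begin{equation}\label{e:pullback}
Z_{\phi\otimes\xi}\big|_{X(V_n)}=Z_\phi\cdot\vartheta_\xi
\qquad(\phi\in\cS(V_n^k)).
\end{equation}

Let $M\subset\CH^r(X)$ be the span of the classes $(l\otimes1)Z_\phi$, where
$\phi\in\cS(V^r)$ and $l$ is a linear form on $\cA(V,r)$. Let $M^\perp$ be the
span of those with $l(\sigma^\circ)=0$.

\begin{lemma}\label{l:component}
The module $M^\perp$ has no subquotient isomorphic to $\pi$, and
$M=\Theta(\pi)\oplus M^\perp$. The component $y_\pi\in\Theta(\pi)$ of $y\in M^K$
is the image of $y$ under a Hecke operator which is the identity on $\pi^K$.
\end{lemma}

\begin{proof}
Write $\cA(V,r)=\sigma^\circ\oplus\cA_1\oplus\cA_2\oplus\cA_3$. Here $\cA_1$
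comes from the other cuspidal representations nearly equivalent to $\sigma$,
$\cA_2$ comes from the remaining cuspidal representations, and $\cA_3$ is the
orthogonal complement of the cusp forms. Then $M=\Theta(\pi)+M^\perp$, and
$M^\perp$ is the sum of the contributions of $\cA_1$ and of $\cA_2\oplus\cA_3$.

By \cite[Theorem~2.5.2]{Mok}, the constituents of $\cA_1$ are tempered and not
isomorphic to $\sigma^\circ$. By Lemma~\ref{l:theta}, their contribution is a
sum of irreducible modules different from $\pi$.

The Hecke eigenvalues of $\sigma$ outside $S$ do not occur in $\cA_3$. Indeed,
an eigenform in $\cA_3$ has a non-zero constant term along a parabolic subgroup
with Levi factor $\GL_j\times G_{r-j}$, $j\ge1$. By holomorphy, the positive
real scalars in $\GL_j$ act on this term by $|\det|_E^r$. The square root of
the modulus character is $|\det|_E^{r-j/2}$. So at an unramified split place,
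$j$ of the Satake parameters have a product of absolute value different from
one, whereas $\sigma$ is tempered.

Now let $y$ belong to the contribution of $\cA_2\oplus\cA_3$. It involves
finitely many $Z_\phi$. There is thus a spherical Hecke operator $t$ on $G^S$
which acts by $1$ on the spherical vectors of $\sigma$ and kills the
$\cA_2\oplus\cA_3$-parts of these $Z_\phi$. By Howe's matching of spherical
Hecke algebras (see the appendix of \cite[I]{Liu1}), there is a spherical Hecke
operator $t^H$ on $H^S$ with $\omega(t)\phi=\omega(t^H)\phi$ for all $\phi$
which are standard outside $S$. Then $t^Hy=0$, while $t^H$ acts by $1$ on the
spherical vectors of $\pi$. So $y$ has zero image in any subquotient isomorphic
to $\pi$. This proves the first two assertions.

Let $I$ be the annihilator of $\pi^K$ in the Hecke algebra $\mathcal H_K$, and
put $y'=y-y_\pi$. The module $\mathcal H_Ky'/Iy'$ is $\pi^K$-isotypic, hence
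zero. So $y'=ty'$ for some $t\in I$, and $y_\pi=(1-t)y$.
\end{proof}

For $\phi\in\cS(V^r)$ and $a\in\pi$, define $\theta^*(\phi,a)\in\sigma^\circ$ by
\[
\ip{\theta^*(\phi,a),f}=\ip{\theta(\phi,f),a}\qquad(f\in\sigma^\circ).
\]
If $\phi$ is $K$-invariant, the $\sigma^\circ$-part of $Z_\phi$ is
$\sum_a\theta^*(\phi,a)\otimes\Theta(a)$, where $a$ runs over an orthonormal
basis of $\pi^K$. This is checked by pairing with $f$. Consequently
\begin{equation}\label{e:component}
\bigl((l\otimes1)Z_\phi\bigr)_\pi=\sum_al\bigl(\theta^*(\phi,a)\bigr)\,\Theta(a).
\end{equation}

\subsection{Inner product formulas}
The first formula is the geometric inner product formula (cf.\ \cite[\S3]{Li}).
We recall its derivation to fix the constant.

\begin{proposition}\label{p:geometric}
Let $z_i\in\CH^{r'}(X')$ be the image of $\theta(\phi_i,f'_i)\in\pi'$. The
pairing \eqref{e:ip'} is given by
\[
\ip{z_1,z_2}=c'\int_{G'_S}\ip{\omega(g)\phi_1,\phi_2}\,
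\overline{\ip{\sigma'(g)f'_1,f'_2}}\,dg,\qquad
c'=\frac{2L^S(1,\Pi')L^S(1,\eta)}{\Delta^S_{2r'+1}}.
\]
In particular it is positive definite on $\pi'$.
\end{proposition}

\begin{proof}
By \cite{KM} and the Siegel--Weil formula \cite{Ich}, the degree of
$Z_{\phi_1}(g_1)\cdot\overline{Z_{\phi_2}(g_2)}$ is
$\deg c_1(\mathcal L)^{2r'}$ times the Siegel Eisenstein series of
$\mathcal F_{\phi_1\otimes\bar\phi_2}$ at $s=\frac12$, evaluated at
$\iota(g_1,g_2)$ and twisted by the usual character of $\det g_2$. Integrate
against $\overline{f'_1(g_1)}f'_2(g_2)$ and unfold by the doubling method. The
places outside $S$ contribute
\[
L^S(1,\Pi')\Big/\prod_{i=1}^{2r'}L^S(i+1,\eta^{i+1})=c'/2 .
\]
The factor $2$ comes from \eqref{e:degree}. The sign in \eqref{e:ip'} cancels
the product of the constants in \eqref{e:doubling}.
\end{proof}

\begin{theorem}[Theorem~1.5 in \cite{LL2}]\label{t:LL}
Under Assumption~\ref{a:LL}, we have $L(\frac12,\Sigma)=0$, the height pairing
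is defined on $\Theta(\pi)$, and
\begin{equation}\label{e:aipf}
\ip{\Theta(a_1),\Theta(a_2)}_{\mathrm{BB}}
=(-1)^rL'(\tfrac12,\Sigma)\,\ip{a_1,a_2}\qquad(a_i\in\pi).
\end{equation}
\end{theorem}

In \cite{LL2} the right-hand side is written as $L'(\frac12,\Sigma)/\Delta_{2r}$
times the product of the normalized local doubling integrals, the archimedean
ones being denoted by $C_r$. We have rewritten it by \eqref{e:doubling} and
\eqref{e:ip}. The modularity hypothesis made there is removed by
\cite[Corollary~B]{Ra}. Hypothesis~6.6 is not needed in the absence of almost
unramified places \cite[Remark~1.9]{LL2}.

\subsection{Fourier--Jacobi periods}
Let $f\in\cA(V,r)$, $\xi\in\cS(\mathsf L_\A^{r'})$ and $f'\in\sigma'^\circ$. For
even $n$ we put $J=G=G'$ and
\[
\FJ(f,\xi,f')=\int_{[G]}f(g)\,\vartheta_\xi(g)\,\overline{f'(g)}\,dg .
\]

Let $n$ be odd, and write the elements of $V^r$ as $(x',x_r)\in V^{r'}\times V$.
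The subgroup $G'\subset G$ acts in the variable $x'$. Let $N\subset G$ be
generated by the $m(a)$ with $xa=(x'+x_ry,x_r)$ and by the $n(b)$ with $b$
supported in the last row and column. It is a Heisenberg group. Its center $C$
consists of the elements $n_r(b)=n(\operatorname{diag}(0,\dots,0,b))$. Put
$J=N\rtimes G'$. This group acts on functions on $V^r$ separately for each value
of $x_r$. The map $\operatorname{res}\Phi=\Phi(\,\cdot\,,e)$ satisfies
\begin{equation}\label{e:res}
\operatorname{res}\bigl(\omega_V(ug,h')\Phi\bigr)
=\bigl(\omega_{V'}(g,h')\otimes\nu(ug)\bigr)\operatorname{res}\Phi
\end{equation}
for $u\in N$, $g\in G'$ and $h'\in H'$. Here $\nu$ is the Heisenberg--Weil
representation of $J$ on functions on $\mathsf L^{r'}$ which extends
$\omega_{\mathsf L}$ and has central character $n_r(b)\mapsto\psi(\lambda b)$. We
extend $\vartheta_\xi$ to $J(\A)$ by means of $\nu$, and put
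\[
\FJ(f,\xi,f')=\int_{[G']}\int_{[N]}f(ug)\,\overline{\vartheta_\xi(ug)}\;
\overline{f'(g)}\,du\,dg .
\]
Both periods converge since $f'$ is cuspidal.

For two triples $\mathbf f_i=(f_i,\xi_i,f'_i)$ with $f_i\in\sigma^\circ$, put
\begin{equation}\label{e:localFJ}
B_S(\mathbf f_1,\mathbf f_2)=\int_{J_S}\ip{\sigma(j)f_1,f_2}\,W(j)\,
\overline{\ip{\sigma'(g)f'_1,f'_2}}\,dj .
\end{equation}
Here $g$ is the image of $j$ in $G'$, and $W(j)$ is
$\ip{\omega_{\mathsf L}(j)\xi_1,\xi_2}$ for even $n$ and
$\overline{\ip{\nu(j)\xi_1,\xi_2}}$ for odd $n$.

\begin{theorem}[Theorem~1.4 in \cite{BLX}]\label{t:BLX}
We have
\[
\FJ(\mathbf f_1)\overline{\FJ(\mathbf f_2)}=\frac{\Delta_{2r}^S}{2^{\beta-1}}\,
\frac{L^S(\frac12,\Sigma\times\Pi')}{L^S(1,\Sigma,\As^+)L^S(1,\Sigma',\As^+)}\,
B_S(\mathbf f_1,\mathbf f_2).
\]
\end{theorem}

This is the polarized form of the statement in \cite{BLX}. In positive corank
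the local integrals are regularized there. In our case the regularization has
no effect, by Lemma~\ref{l:convergence}(2).

\section{Diagonal cycles and Fourier--Jacobi periods}\label{s:seesaw}
Let $z\in\pi'$. If $K_2\subset K$, then $D_K(z)$ is the average of $D_{K_2}(z)$
over $K$. Averaging $p$ over $K$ does not change $\ip{p,a}$ for $a\in\pi^K$. So
it suffices to prove Theorem~\ref{t:cycle} for small $K$. We choose finitely many
triples $(\Phi_i,\xi_i,f'_i)$ with $\Phi_i\in\cS(V^r)^K$, and a number
$\varrho$, as follows.

If $n$ is even, write $z=\sum_i\theta(\Phi_i\otimes\xi_i,f'_i)$. Take $K$ fixing
all $\Phi_i$, and put $\varrho=1$.

If $n$ is odd, write $z=\sum_i\theta(\phi_i,f'_i)$. Let all $\xi_i$ be equal to
one function $\xi$ of norm one. Take $K$ fixing all
$\phi_i\otimes\xi\in\cS(V^{r'})$, and put $K'=K\cap H'(\A_f)$. The orbit $Ke$ is
open and compact in the sphere $(x,x)=\lambda$ of $V_f$. So there is a
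$K$-invariant $\varphi\in\cS(V)$ whose restriction to the adelic sphere is the
characteristic function of $H(F_\infty)Ke$. Put
\[
\Phi_i=\phi_i\otimes\xi\otimes\varphi,\qquad\varrho=\vol(K')/\vol(K).
\]

\begin{proposition}\label{p:seesaw}
We have $D_K(z)=\varrho\sum_i\FJ(Z_{\Phi_i},\xi_i,f'_i)\in M$. Hence
$D_K(z)_\pi=\Theta(p)$, where $p\in\pi^K$ is determined by
\[
\ip{p,a}=\varrho\sum_i\FJ\bigl(\theta^*(\Phi_i,a),\xi_i,f'_i\bigr)
\qquad(a\in\pi^K).
\]
\end{proposition}

\begin{proof}
The second assertion follows from the first by \eqref{e:component}. For even
$n$, the cycle $D_K(z)$ is the restriction of $z$ to $X$, and the first
assertion is \eqref{e:pullback} integrated against $\overline{f'_i}$.

Let $n$ be odd, and let $q\colon X'_{K'}\to X_K$ be the natural map.
Integration of \eqref{e:series} over $[C]$ against $\psi(-\lambda b)$ retains
the terms with $(x_r,x_r)=\lambda$. By the choice of $\varphi$, only
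$x_r\in Ke$ contributes. The $K$-orbits of such $x$ correspond to the
$K'$-orbits of the tuples $(x''+y,e)$, with $x''\in V_f'^{\,r'}$ and
$y\in\mathsf L_f^{r'}$. Such a tuple occurs in \eqref{e:series} exactly when
$y\in\mathsf L^{r'}$ and $x''$ occurs in the series for $X'$. Its orthogonal
complement in $V$ is that of $x''$ in $V'$, so $Z(x)_K=q_*Z(x'')_{K'}$. By
\eqref{e:res}, we obtain
\[
\int_{F\backslash\A}Z_{\Phi_i}(n_r(b)ug)\,\psi(-\lambda b)\,db
=\vartheta_\xi(ug)\cdot q_*Z_{\phi_i}(g).
\]
Now $\int_{[N]}|\vartheta_\xi(ug)|^2du=\|\xi\|^2=1$. Therefore
$\sum_i\FJ(Z_{\Phi_i},\xi,f'_i)=q_*z$, and $D_K(z)=\varrho\,q_*z$ by definition.
\end{proof}

\section{Proof of Theorem~\ref{t:cycle}}\label{s:local}
\subsection{Reduction to a local identity}
It remains to prove \eqref{e:position}. Keep the notation of
Section~\ref{s:seesaw}, fix $a\in\pi^K$, and put
$\mathbf f_i=(\theta^*(\Phi_i,a),\xi_i,f'_i)$.

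\begin{proposition}\label{p:local}
We have
\[
\varrho^2\sum_{i,k}B_S(\mathbf f_i,\mathbf f_k)
=\frac{\Delta^S_{n+1}}{\Delta^S_{2r'+1}}\cdot\frac{\alpha_S(z,a)}{c\,c'} .
\]
\end{proposition}

Granting this, we combine it with Proposition~\ref{p:seesaw} and
Theorem~\ref{t:BLX}, and insert the values of $c$ and $c'$. We get
\[
|\ip{p,a}|^2=\frac{\Delta^S_{n+1}}{2^\beta}\,
\frac{L^S(\frac12,\Sigma\times\Pi')}
{L_S(\frac12,\Sigma)\,L^S(1,\pi,\Ad)\,L^S(1,\pi',\Ad)}\,\alpha_S(z,a).
\]
By the definition of $\alpha^\natural$, this is \eqref{e:position}. The rest of
the section is devoted to Proposition~\ref{p:local}.

\subsection{Convergence}
Fix $v\in S$. Let $g$ belong to a unitary group in $k$ variables over $F_v$,
and take the split torus part of its Cartan decomposition. Let
$x(g)\in\mathbb R^k$ be the list, in decreasing order, of the values of
$\log|\cdot|_v$ on its eigenvalues. Put
\[
\|x\|=\sum_i|x_i|,\qquad d(x)=\sum_{i<j}|x_i-x_j|,\qquad
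d(x;y)=\sum_{i,j}|x_i-y_j|.
\]
In Cartan coordinates the Haar measure has density $O(e^{d(x)})$. We call a
function \emph{tempered} if it is $O\bigl(e^{-d(x)/2}(1+\|x\|)^A\bigr)$ for some
$A$. The matrix coefficients of $\sigma_v$, $\sigma'_v$ and $\pi_v$ which we use
are tempered.

For any unitary dual pair, with $x=x(g)$ and $y=x(h)$, we have
\begin{equation}\label{e:weilbound}
|\ip{\omega(g,h)\phi_1,\phi_2}|\ll e^{-d(x;y)/2}.
\end{equation}
This is seen in a Schr\"odinger model where the split tori act by dilations. If
$x$ and $y$ have the same length, then
\begin{equation}\label{e:inequality}
d(x;y)\ge d(x)+d(y)+\|x-y\|,
\end{equation}
because $|x_i-y_j|+|x_j-y_i|\ge(x_i-x_j)+(y_i-y_j)$ for $i<j$.

\begin{lemma}\label{l:convergence}
Let $\mu$ be a tempered function on $H_v$.
\begin{enumerate}
\item The function
$g\mapsto\int_{H_v}|\ip{\omega_V(g,h)\phi_1,\phi_2}\,\mu(h)|\,dh$ on $G_v$ is
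tempered.
\item The local factor of \eqref{e:localFJ} converges absolutely when the
coefficient of $\sigma_v$ is replaced by any tempered function on $G_v$.
\item Let $n$ be odd and $\mu'$ a tempered function on $G'_v$. Then
$\ip{\omega_{V'}(g,h)\phi_1,\phi_2}\,\mu'(g)\mu(h)$ is integrable on
$G'_v\times H'_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit polynomial factors and include the densities in the bounds.

(1) By \eqref{e:weilbound} and \eqref{e:inequality}, the integrand is
$O(e^{-d(x)/2-\|x-y\|/2})$.

(2) For even $n$ we have $W(g)\ll e^{-\|x\|/2}$, and the other factors cancel
the density.

Let $n$ be odd. Conjugating by compact elements, we may take $g$ in the split
torus of $G'_v$. Choose a polarization $N/C=N^-\times N^+$ by eigenspaces such
that $g$ expands $N^+$ and contracts $N^-$, in the weak sense. Write
$ug=n_r(b)\,u^-gu^+$. Then $du=e^{\|x\|}\,db\,du^-du^+$ up to a constant. In the
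corresponding Schr\"odinger model,
\[
|W(u^-gu^+)|\le e^{-\|x\|/2}R(u^-,u^+),
\]
where $R$ is rapidly decreasing and independent of $g$. The elements $u^\pm$
change the bound for a tempered function only by a factor of polynomial growth
in $u^\pm$. So the integrals over $u^\pm$ are harmless.

Put $t=\max(0,\log|b|_v)$. The Cartan coordinates of $n_r(b)g\in G_v$ are
$(x,t,-t)$, up to order and a bounded error. The value of $d$ on this vector is
$d(x)+2\sum_i\max(|x_i|,t)+2t$. Since $db$ has density $e^t$, the integrand is
bounded by
\[
\exp\Bigl(\tfrac12\|x\|-\sum_{i=1}^{2r'}\max(|x_i|,t)\Bigr)
\le\exp\Bigl(-\tfrac12\sum_{i=1}^{2r'}\max(|x_i|,t)\Bigr).
\]
This is integrable in $(x,t)$ since $r'\ge1$.

(3) Viewed in $H_v$, the element $h$ has one more coordinate, equal to $0$. So
$\mu(h)\ll e^{-(d(y)+\|y\|)/2}$. Let $\tilde x$ be obtained from $x$ by
inserting $0$. Then $d(\tilde x)=d(x)+\|x\|$ and $d(\tilde x;y)=d(x;y)+\|y\|$.
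By \eqref{e:inequality} for $\tilde x$ and $y$, the integrand is
$O(e^{-(\|\tilde x-y\|+\|x\|)/2})$.
\end{proof}

\subsection{Duality of the doubling integrals}
The inner product \eqref{e:ip} is an integral over $G_S$. We need the same
constant for the integral over $H_S$.

\begin{lemma}\label{l:duality}
For $g\in G_S$, $\phi_i\in\cS(V^r)$ and $a_i\in\pi$,
\[
\int_{H_S}\ip{\omega(g,h)\phi_1,\phi_2}\,\overline{\ip{\pi(h)a_1,a_2}}\,dh
=c\,\ip{\sigma(g)\theta^*(\phi_1,a_1),\theta^*(\phi_2,a_2)}.
\]
\end{lemma}

A duality of this kind is used in \cite[\S3.4]{Xue1}. At finite places it is a
form of the character identity of Gan and of Mesland and \c{S}eng\"un
\cite{MS}, and \eqref{e:SW} below is a form of the local Siegel--Weil formula
of \cite{GI1}. We give a proof, since the measures matter.

\begin{proof}
Fix $v\in S$ and drop it from the notation. For Schwartz functions $\Phi$,
$\Phi'$ on $V^{2r}$, the product $\mathcal F_\Phi\overline{\mathcal F_{\Phi'}}$
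transforms by the modulus character of $P$. So it is a density on
$P\backslash G_{2r}$. We integrate it over the open orbit of $G$ and over the
big Bruhat cell. This gives a Haar measure $d^0g$ such that
\[
\int_G(\mathcal F_\Phi\overline{\mathcal F_{\Phi'}})(\gamma\,\iota(g,1))\,d^0g
=\int(\mathcal F_\Phi\overline{\mathcal F_{\Phi'}})(w\,n(b))\,db,
\]
where $w$ is the standard Weyl element. The change of variables $g\mapsto b$ is
defined over $F$, and the modulus character is the absolute value of an
$F$-rational character. So these $d^0g$ may serve as the measures $d^0g_v$ of
Section~\ref{ss:measures}.

Up to a Weil index, $b\mapsto\mathcal F_\Phi(w\,n(b))$ is the Fourier transform
of $T\mapsto\int_H\Phi(h^{-1}x_T)\,d^0h$. By the Plancherel formula and
\eqref{e:measure}, the right-hand side above equals
$\int_H\ip{\omega(h)\Phi,\Phi'}\,d^0h$. Take $\Phi=\omega(g')\phi\otimes\bar\phi$
and $\Phi'=\phi\otimes\bar\phi$, and put $Q(g,h)=\ip{\omega(g,h)\phi,\phi}$. By
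\eqref{e:doubling}, we obtain
\begin{equation}\label{e:SW}
\int_GQ(gg',1)\overline{Q(g,1)}\,d^0g=\int_HQ(g',h)\overline{Q(1,h)}\,d^0h .
\end{equation}

Let $v$ be finite. Factor $\theta$, $\theta^*$ and the inner products into local
ones. By Lemma~\ref{l:theta}, the full lifts of $\sigma_v$ and $\pi_v$ are
irreducible. So there are real numbers $c_G\ne0$ and $c_H$ with
\begin{align*}
\int_G\ip{\omega(g)\phi_1,\phi_2}\overline{\ip{\sigma(g)f_1,f_2}}\,d^0g
&=c_G\ip{\theta(\phi_1,f_1),\theta(\phi_2,f_2)},\\
\int_H\ip{\omega(h)\phi_1,\phi_2}\overline{\ip{\pi(h)a_1,a_2}}\,d^0h
&=c_H\ip{\theta^*(\phi_1,a_1),\theta^*(\phi_2,a_2)}.
\end{align*}
Choose $\phi$ with $\theta(\phi,\cdot)\ne0$. The maps $\theta(\phi,\cdot)$ and
$\theta^*(\phi,\cdot)$ are adjoint and of finite rank. So, after scaling $\phi$,
there are unit vectors $f$ and $a$ with $\theta(\phi,f)=a$ and
$\theta^*(\phi,a)=f$.

Multiply \eqref{e:SW} by $\overline{\ip{\sigma(g')f,f}}$ and integrate over
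$g'$. Both double integrals converge absolutely. Indeed,
$Q(g,1)\ll e^{-(d(x)+\|x\|)/2}$ lies in the Harish-Chandra Schwartz space,
which settles the left-hand side. The same bound holds for $Q(1,h)$, and then
\eqref{e:inequality} bounds the right-hand integrand by
$e^{-(\|x-y\|+\|y\|)/2}$ times a polynomial. We integrate first over $g'$. The
left-hand side becomes
\[
c_G\int_G\overline{Q(g,1)}\,\ip{a,\theta(\phi,\sigma(g)f)}\,d^0g
=c_G\int_G\overline{Q(g,1)}\,\ip{\sigma(g)f,f}\,d^0g=c_G^2 .
\]
The right-hand side becomes
\[
c_G\int_H\overline{Q(1,h)}\,\ip{\pi(h)a,a}\,d^0h=c_Gc_H .
\]
Hence $c_G=c_H$.

Let $v$ be real. By \eqref{e:real}, the local factor of the integral in
\eqref{e:ip} is $\|\phi^0\|^{-2}\int_G|Q(g,1)|^2d^0g$, with $\phi=\phi^0$. The
local factor of the integral in the lemma, for $g=1$, is
$\|\phi^0\|^2\vol(H,d^0h)$. These agree by \eqref{e:SW} with $g'=1$.

The measures on $G_S$ and $H_S$ contain the same factor $(\Delta_{2r}^S)^{-1}$.
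So \eqref{e:ip} gives the lemma for $g=1$. The general case follows from
equivariance at the finite places and from \eqref{e:real} at the real places.
\end{proof}

\subsection{Proof of Proposition~\ref{p:local}}
By Lemma~\ref{l:duality},
\begin{multline}\label{e:triple}
c\,B_S(\mathbf f_i,\mathbf f_k)
=\int_{J_S}\int_{H_S}\ip{\omega_V(j,h)\Phi_i,\Phi_k}\,W(j)\\
\times\overline{\ip{\sigma'(g)f'_i,f'_k}}\;\overline{\ip{\pi(h)a,a}}\,dh\,dj .
\end{multline}
This converges absolutely by Lemma~\ref{l:convergence}(1) and (2).

Suppose that $n$ is even. The product of the first two factors is
\[
\ip{\omega_{V'}(g,h)(\Phi_i\otimes\xi_i),\Phi_k\otimes\xi_k}.
\]
Integrate first over $G_S$, apply Proposition~\ref{p:geometric}, and sum over
$i$ and $k$. The result is $\alpha_S(z,a)/c'$. Since $n+1=2r'+1$ and
$\varrho=1$, the proposition holds in this case.

Suppose that $n$ is odd. We use Fourier inversion along $C$ and then unfold
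along an orbit, a technique used for local Bessel and Whittaker periods of
theta lifts in \cite{Liu2} and \cite{FM}. Let $\Omega=H_S\,e$ be the sphere
$(y,y)=\lambda$ in $V_S$. Give it the measure $d\mu$ determined by
$dy=d\mu\,d\lambda$.

We first compare $d\mu$ with the quotient measure. In \eqref{e:measure} for
$V_v$, move the last vector to $e$, split the other vectors along
$V'_v\oplus\mathsf L_v$, and apply \eqref{e:measure} for $V'_v$. This gives
$d\mu_v=\kappa_v\,d^0h_v/d^0h'_v$. Here $\kappa_v$ is the Jacobian, for the
self-dual measures, of an $F$-rational change of coordinates in $T$. So
$\prod_{v\in S}\kappa_v=1$, and
\[
d\mu=\kappa\,\frac{dh}{dh'},\qquad
\kappa=\frac{\Delta^S_{2r}}{\Delta^S_{2r-1}}=\frac{\Delta^S_{n+1}}{\Delta^S_{2r'+1}} .
\]

For Schwartz functions $\Psi_1$, $\Psi_2$ on $V_S^r$, Fourier inversion gives
\begin{multline*}
\int_{F_S}\ip{\omega(n_r(b))\Psi_1,\Psi_2}\,\psi(-\lambda b)\,db
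=\int_\Omega\ip{\Psi_1(\cdot,y),\Psi_2(\cdot,y)}\,d\mu(y)\\
=\kappa\int_{H'_S\backslash H_S}
\ip{\operatorname{res}\omega(h_2)\Psi_1,\operatorname{res}\omega(h_2)\Psi_2}\,dh_2 .
\end{multline*}
Inversion is valid because the first integrand is integrable by
\eqref{e:weilbound}, and the integral over the sphere is continuous at
$\lambda\ne0$.

Apply this to $\Psi_1=\omega(j,h)\Phi_i$ and $\Psi_2=\Phi_k$. Let
$\tilde K$ be the $S$-component of $H(F_\infty)K$. It fixes $a$ and all
$\Phi_i$. By the choice of $\varphi$, the function
$\operatorname{res}\omega(h)\Phi_i$ is zero unless $h\in H'_S\tilde K$. The set
$H'_S\backslash H'_S\tilde K$ has volume $\varrho^{-1}$. So we may take
$h_2\in\tilde K$ and absorb it into $h$, which gives a factor $\varrho^{-1}$.
The integral over $h$ then runs over $H'_S\tilde K$, and equals $\varrho^{-1}$
times the integral over $H'_S$. As
$\operatorname{res}\Phi_i=\phi_i\otimes\xi$, the relation \eqref{e:res} turns
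\eqref{e:triple} into
\begin{multline*}
\frac{\kappa}{\varrho^2}\int_{G'_S}
\Bigl(\int_{(N/C)_S}|\ip{\nu(ug)\xi,\xi}|^2\,du\Bigr)\,
\overline{\ip{\sigma'(g)f'_i,f'_k}}\\
\times\int_{H'_S}\ip{\omega_{V'}(g,h')\phi_i,\phi_k}\,
\overline{\ip{\pi(h')a,a}}\,dh'\,dg .
\end{multline*}
The integral over $N/C$ equals $\|\xi\|^4=1$, by the orthogonality relations
for the Heisenberg group. By Lemma~\ref{l:convergence}(3) we may exchange the
two remaining integrals. Applying Proposition~\ref{p:geometric} and summing over
$i$ and $k$, we get
\[
c\sum_{i,k}B_S(\mathbf f_i,\mathbf f_k)=\frac{\kappa}{\varrho^2c'}\,\alpha_S(z,a).
\]
This proves Proposition~\ref{p:local}, and with it Theorem~\ref{t:cycle}. \qed

\section{Proof of Corollary~\ref{c:criterion}, Theorem~\ref{t:height} and
Theorem~\ref{t:converse}}\label{s:end}

\subsection{Proof of Corollary~\ref{c:criterion} and Theorem~\ref{t:height}}
For tempered representations, the local period is non-zero exactly when the
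local $\operatorname{Hom}$ space is non-zero. See \cite{BP}, and
\cite[Theorem~6.4.1]{SV} for the split places. So condition (2) of
Corollary~\ref{c:criterion} is equivalent to $\alpha^\natural\not\equiv0$. Since
$\pi$ is irreducible, $\Theta$ is zero or injective. The corollary now follows
from Theorem~\ref{t:cycle}.

Under Assumption~\ref{a:LL}, Theorem~\ref{t:LL} gives
\[
\ip{D(z,a),D(z,a)}_{\mathrm{BB}}
=|\ip{p,a}|^2\ip{\Theta(a),\Theta(a)}_{\mathrm{BB}}
=(-1)^rL'(\tfrac12,\Sigma)\,|\ip{p,a}|^2 .
\]
Since $L(\frac12,\Sigma)=0$, we have
\begin{equation}\label{e:derivative}
L'(\tfrac12,\bar\pi\times\pi')=L'(\tfrac12,\Sigma)\,L(\tfrac12,\Sigma\times\Pi').
\end{equation}
So \eqref{e:height} follows from \eqref{e:position}. \qed

\subsection{Proof of Theorem~\ref{t:converse}}
Let $n$ be even. The map $f\otimes\xi\mapsto f\,\vartheta_\xi$ is
$G(\A_f)$-equivariant, and sends $\sigma^\circ\otimes\cS(\mathsf L_\A^r)$ to cusp
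forms in $\cA(V',r)$. Fix a finite split place $v$ and a supercuspidal
representation $\tau$ of $G_v=\GL_{2r}(F_v)$. The representation
$\omega_{\mathsf L,v}$ is realized on Schwartz functions on $F_v^{2r}$, and
$\sigma_v$ is generic. By Rankin--Selberg theory \cite{JPSS}, $\tau$ is a
quotient of $\sigma_v\otimes\omega_{\mathsf L,v}$. So the summand of
$\sigma_v\otimes\omega_{\mathsf L,v}$ in the Bernstein component of $\tau$
contains a non-zero vector $\sum_if_{i,v}\otimes\xi_{i,v}$. We take the
$\xi_{i,v}$ linearly independent and the $f_{i,v}$ non-zero. Fix a non-zero
vector $f^v$ away from $v$, and put $f_i=f_{i,v}\otimes f^v\in\sigma^\circ$.

We claim that $\sum_if_i\,\vartheta_{\xi_{i,v}\otimes\xi^v}\ne0$ for some
$\xi^v$. Suppose not. Let $\mathcal N$ be the Heisenberg group underlying
$\omega_{\mathsf L}$, and extend the theta functions to
$\mathcal N(\A)\rtimes G(\A)$. Fix $\xi^v\ne0$ and $g\in G(\A)$. The function
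\[
u\mapsto\sum_if_i(g)\,\vartheta_{\xi_{i,v}\otimes\xi^v}(ug)
\]
on $[\mathcal N]$ vanishes on $\mathcal N(\A_f^v)$, since such $u$ only change
$\xi^v$. By strong approximation it vanishes identically. The map
$\xi\mapsto\vartheta_\xi(\,\cdot\,g)$ is injective, so $f_i(g)=0$ for all $i$ and
$g$. This is a contradiction.

Hence $\FJ$ is non-zero for some irreducible cuspidal $\sigma'$ such that
$\sigma'_v$ is an unramified twist of $\tau$. By \cite{Mok}, the base change of
$\sigma'$ is cuspidal. It is conjugate self-dual and regular algebraic, since
$\sigma'_\infty$ is a discrete series representation. So $\sigma'$ is tempered
by \cite[Theorem~1.2]{Ca}. The form
\[
(\Phi\otimes\xi,f',a)\mapsto\FJ(\theta^*(\Phi,a),\xi,f')
\]
is $G(\A_f)$-invariant. It is non-zero, because the $\theta^*(\Phi,a)$ span
$\sigma^\circ$. Thus $\pi'\ne0$, and $z\mapsto p$ is a non-zero
$H(\A_f)$-equivariant map $\pi'\to\pi$. This map is onto, so the $D_K(z)_\pi$
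span $\Theta(\pi)$. Conditions (2) and (3) hold by \eqref{e:position}. Varying
the Bernstein component of $\tau$, we get infinitely many $\sigma'$.

Finally, an invariant height pairing satisfies
$\ip{\Theta(a_1),\Theta(a_2)}_{\mathrm{BB}}=\mathfrak h\ip{a_1,a_2}$ for a scalar
$\mathfrak h$. Since $V$ is incoherent and $\pi\ne0$, the root number of
$\Sigma$ is $-1$ by theta dichotomy (see \cite[\S2]{Li}). So
\eqref{e:derivative} holds without Assumption~\ref{a:LL}. By
Theorem~\ref{t:cycle}, the formula \eqref{e:height} then reads
\[
\mathfrak h\,|\ip{p,a}|^2=(-1)^rL'(\tfrac12,\Sigma)\,|\ip{p,a}|^2 .
\]
For our $\sigma'$ some $\ip{p,a}$ is non-zero, so this is equivalent to
\eqref{e:aipf}. \qed

\end{document}
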